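\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Global solutions and Haff's law]{Global solutions and Haff's law for inelastic hard spheres with large plane-symmetric data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 35Q20; Secondary 76T25, 82C40}
\keywords{Inelastic Boltzmann equation, gain term, viscoelastic hard spheres, large data, Haff's law}

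\begin{abstract}
We prove that the Boltzmann equation for viscoelastic hard spheres, with one periodic space variable and three velocity variables, has a unique global smooth solution for every nonnegative, smooth and rapidly decaying datum. There is no smallness condition and no truncation of the kernel. Every such solution becomes spatially homogeneous and Maxwellian in relative entropy, and its temperature is asymptotic to an explicit multiple of $t^{-5/3}$. For a constant restitution coefficient $e$ we obtain global solutions below a mass threshold which grows like $(1-e)^{-1/2}$ as $e\to1$. The proofs rest on a scale invariant estimate for the gain term, which holds without weights at all relative speeds.
\end{abstract}

\maketitle

\section{Introduction}

The collision operator for inelastic hard spheres is $Q=Q^+-Q^-$, where
\begin{equation}\label{D:Q}
\int_{\R^3}Q^+(f,g)\,\psi\,dv=\int f g_*\,\psi(v')\,d\lambda,\qquad
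Q^-(f,g)=f\,Lg,\quad Lg=\int_{\R^3}|u|\,g_*\,dv_* .
\end{equation}
Here $u=v-v_*$, $s=u\cdot\omega$ is the impact speed, and $d\lambda=\pi^{-1}s\,d\omega\,dv\,dv_*$ on the subset $\{s>0\}$ of $\R^3\times\R^3\times S^2$. The velocities after collision are
\[
v'=v-p(s)\,\omega,\qquad v'_*=v_*+p(s)\,\omega,\qquad p(s)=\tfrac12(1+e(s))\,s .
\]
The function $e$, with values in $(0,1]$, is the restitution coefficient. We put $\vartheta(s)=se(s)$ and $J=e\vartheta'$, and we always assume that
\begin{equation}\label{H}
\vartheta\in C^1(0,\infty)\text{ is concave},\qquad J(s)\geq c(1+s)^{-C}\ \text{ for some }c,C>0 .
\end{equation}
Then $e$, $\vartheta'$ and $J$ are nonincreasing, $J\le\vartheta'\le e$, and $J(0+)=e_0^2$ with $e_0=e(0+)$. Constant coefficients satisfy \eqref{H}. So does $e=(1+as^\gamma)^{-1}$ with $0<\gamma\le1$, for which $\vartheta'=(1-\gamma)e+\gamma e^2$. So does the usual law for \emph{viscoelastic spheres} \cite{AL10,CHMR},
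\begin{equation}\label{D:visco}
e+a\,s^{1/5}e^{3/5}=1,\qquad a>0,
\end{equation}
for which $\vartheta'=e(2+3e)/(3+2e)$. We study the plane-symmetric problem
\begin{equation}\label{E:B}
\partial_tf+v_1\partial_xf=Q(f,f),\qquad f(0)=f_0,\qquad x\in\T=\R/\mathbb Z,\quad v\in\R^3 .
\end{equation}

Inelastic collisions contract phase space, and the $H$-theorem fails. Thus the theory of DiPerna and Lions \cite{DL} is not available, and global existence for large inhomogeneous data has remained open; see the surveys \cite{Vi,CHMR}. Global solutions were constructed near vacuum by Alonso \cite{Al}, for a heated and weakly inhomogeneous gas by Tristani \cite{Tr}, and near equilibrium in a nearly elastic regime by Alonso, Lods and Tristani \cite{ALT}. Benedetto and Pulvirenti \cite{BP} treated a model in which the velocity is a scalar.

For elastic collisions more is known about \eqref{E:B}. Following Bony \cite{Bo} and Cercignani \cite{Ce}, Biryuk, Craig and Panferov \cite{BCP} and Wynter \cite{Wy} obtained large strong solutions for bounded kernels which vanish at small relative speed. Very recently Zhu \cite{Zh} settled the case of elastic hard spheres. His proof uses the $H$-theorem, and a pointwise bound on $Q^+$ based on the orthogonality of $v'-v$ and $v_*'-v$. Both are lost when $e<1$.

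A second question is how the gas cools. For spatially homogeneous viscoelastic spheres, Alonso and Lods \cite{AL10,AL13,AL14} proved that the temperature is of order $t^{-5/3}$ (the generalized Haff law) and that the rescaled solution tends to a Maxwellian. In a large box, however, homogeneous cooling is unstable, and clusters and shear flows appear \cite{GZ}. Brilliantov, Salue\~na, Schwager and P\"oschel \cite{BSSP} predicted from simulations and hydrodynamics that for viscoelastic particles these structures are only transient.

We answer both questions for \eqref{E:B}. Let $\mathcal S$ be the space of smooth functions on $\T\times\R^3$ which decay rapidly in $v$ together with all their derivatives.

\begin{thm}\label{T:global}
There is an absolute constant $c_0>0$ with the following property. Assume \eqref{H}, and let $0\le f_0\in\mathcal S$ have mass $m>0$ with
\begin{equation}\label{E:mass}
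m\sqrt{1-e_0}\le c_0\,e_0^{9}.
\end{equation}
Then \eqref{E:B} has a unique nonnegative solution $f\in C^1([0,\infty);\mathcal S)$. In particular, if $e_0=1$ there is no restriction on the size of $f_0$.
\end{thm}

Write $M_{U,\theta}=(2\pi\theta)^{-3/2}\exp(-|v-U|^2/2\theta)$. By Galilean invariance we may assume that the total momentum is zero. We set
\[
\Theta(t)=\frac1{3m}\iint|v|^2f\,dx\,dv,\qquad
\cH(t)=\iint f\log\frac{f}{mM_{0,\Theta(t)}}\,dx\,dv .
\]

\begin{thm}\label{T:Haff}
Assume \eqref{H} and $1-e(s)\sim as^\gamma$ as $s\to0$, with $a,\gamma>0$. Then every solution given by Theorem~\ref{T:global} satisfies, as $t\to\infty$,
\[
\cH(t)\to0,\qquad
\Theta(t)\sim\Big(\frac{1+\gamma}{2}\,\kappa t\Big)^{-\frac2{1+\gamma}},\qquad
\kappa=\frac{2^{3+\gamma}\,\Gamma(2+\gamma/2)}{3\sqrt\pi}\,am .
\]
\end{thm}

With Pinsker's inequality we get the following.

\begin{cor}
For viscoelastic spheres \eqref{D:visco}, every nonzero $0\le f_0\in\mathcal S$ generates a unique global smooth solution. Its density $\int f\,dv$ tends to $m$ in $L^1(\T)$, and $\Theta(t)\sim(3\kappa t/5)^{-5/3}$.
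\end{cor}

\begin{rem}
The substitution $\ell f(\ell t,\ell x,v)$ reduces any period $\ell$ to $1$ and keeps the mass per period. Thus $m$ measures the period in mean free paths. For constant $e$ near $1$, the bound $(1-e)^{-1/2}$ in \eqref{E:mass} has the same order as the length at which homogeneous cooling becomes unstable. We do not decide whether solutions stay smooth when $e_0<1$ and \eqref{E:mass} fails. Our proof of Theorem~\ref{T:Haff} gives no rate for $\cH$.
\end{rem}

Our starting point is an idea of Jiang \cite{Ji}. The symbol of the gain term depends on the sizes of the relative velocity and of the frequency only through their product. Hence the factor $|u|$ in the kernel can be exchanged for regularity, without weights and equally well on every dyadic scale of $|u|$. We use this principle rather than the estimates of \cite{Ji}, which concern elastic collisions. The class of concave laws is invariant under dilations, and this leads in Lemma~\ref{L:plane} to
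\[
\int_{\text{plane}}Q^+(f,g)\le C_0\|f\|_{L^1}\|g\|_{L^1}
\]
for every plane in velocity space, with $C_0$ independent of $e$. For elastic spheres this bound goes back to Carleman \cite{Ca}, and angular averaging of this kind is used in \cite{BCP,Wy}. Inserted directly in Duhamel's formula it gives a divergent integral $\int d\tau/\tau$. We remove the divergence by splitting each dyadic piece according to the product $|u|\tau$, in the way phase space is split in \cite{Ji}, and summing in a Morrey norm. The same lemma provides the compactness behind Theorem~\ref{T:Haff}.

To count collisions we adapt Zhu's combination of an interaction functional with the entropy dissipation \cite[Section 3]{Zh}. Here the dissipation is not bounded a priori, and it has to be estimated together with the number of collisions.

\medskip
\noindent{\bf Notations.}
We set $\lr v=(1+|v|^2)^{1/2}$ and $|g|_k=\int\lr v^k|g|\,dv$, and write $f_*,f',f'_*$ for the values of $f$ at $v_*,v',v'_*$. A bar denotes the integral over $x\in\T$. Further,
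\[
\rho=\int f\,dv,\qquad E=\iint|v|^2f\,dx\,dv,\qquad H=\iint f\log f\,dx\,dv .
\]
For a density $g$ we write $g(B)=\int_Bg$, and $\|\cdot\|$ is the total variation norm. Solutions are always nonnegative and $C^1$ in time with values in $\mathcal S$.

\section{Reduction and the estimate on planes}

The collision measure of $f$ at a point $(t,x)$ is $\mu[f]=ff_*\lambda$. Define
\[
\sN=\int d\mu[f],\qquad \sS=\int\log\frac1{J(s)}\,d\mu[f],\qquad
\sD=\int\log\frac{ff_*}{J(s)f'f'_*}\,d\mu[f].
\]
For a time interval $I=[t_0,t_1]$, let $\mu_I$, $N(I)$, $S(I)$, $D(I)$ and $q(I)$ be the integrals over $I\times\T$ of $\mu[f]$, $\sN$, $\sS$, $\sD$ and $|Q(f,f)|_0$. Mass and momentum are conserved, and
\begin{equation}\label{E:energy}
E(t_0)-E(t_1)=\frac14\int(1-e^2)s^2\,d\mu_I .
\end{equation}
By Lemma~\ref{L:entropy} below, $\sD\ge0$ and
\begin{equation}\label{E:H}
H(t_1)-H(t_0)=\tfrac12\big(S(I)-D(I)\big),\qquad q(I)^2\le2N(I)D(I).
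\end{equation}
Let $\eta>2\log(1/e_0)$. The set where $\log(1/J)>\eta$ is empty or a half line $(s_0,\infty)$ with $s_0>0$ and $e(s_0)<1$. Hence $\log(1/J)\le\eta+C_\eta(1-e^2)s^2$. Since $H$ is bounded below in terms of $m$ and $E(0)$, we obtain
\begin{equation}\label{E:SD}
S([0,t]),\ D([0,t])\le\eta N([0,t])+C_\eta
\end{equation}
with $C_\eta$ independent of $t$.

To construct solutions we restrict $\lambda$ to $\{|u|\le R\}$ in both $Q^+$ and $Q^-$. The relations above remain true. Theorem~\ref{T:global} will follow from the next two lemmas. In them $f$ solves the truncated equation on $[0,T]$ and \eqref{E:mass} holds. The constants depend on $f_0$, $e$ and an upper bound for $T$, but not on $R$.

\begin{lem}\label{L:count}
We have $N([0,T])+\sup_{t\le T}\iint f\log_+f\,dx\,dv\le C$.
\end{lem}

\begin{lem}\label{L:density}
For every $k$ we have $\sup_{t\le T,\,x\in\T}|f(t,x,\cdot)|_k\le C_k$.
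\end{lem}

Theorem~\ref{T:Haff} will follow from two more lemmas, in which $f$ and $e$ are as in that theorem.

\begin{lem}\label{L:window}
Let $I_k$ be intervals with left endpoints $t_k\to\infty$, such that $N_k=N(I_k)\to\infty$ and $N_kD(I_k)\to0$. Then there are $\cM_k=mM_{U_k,\theta_k}$ with $\theta_k\to0$ and
\[
\sup_{t\in I_k}\|f(t)-\cM_k\|_{L^1(\T\times\R^3)}\to0,\qquad
\big\|\mu_{I_k}-|I_k|\,\mu[\cM_k]\big\|=o(N_k).
\]
\end{lem}

\begin{lem}\label{L:relative}
Put $W([t_0,t_1])=\log(\Theta(t_0)/\Theta(t_1))$. In Lemma~\ref{L:window}, assume also that $S(I_k)+W(I_k)\to0$ and
\begin{equation}\label{E:UI}
\lim_{K\to\infty}\limsup_{k\to\infty}\frac1{N_k\Theta(t_k)}\int_{|u|^2\ge K\Theta(t_k)}|u|^2\,d\mu_{I_k}=0 .
\end{equation}
Then $\cH(t_k)\to0$ and $\Theta(t_k)=O(\theta_k)$.
\end{lem}

These lemmas are proved in Sections~\ref{S:global} and~\ref{S:long}. We first deduce the theorems.

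\begin{proof}[Proof of Theorem~\ref{T:global}]
Let $Y_{n,k}=\sum_{|\alpha|\le n}\|\lr v^k\partial^\alpha_{x,v}f\|_{L^1}$. Collisions do not increase the energy, so
\begin{equation}\label{E:bilinear}
|Q(g,\tilde g)|_k\le C_k\big(|g|_{k+1}|\tilde g|_0+|g|_0|\tilde g|_{k+1}\big).
\end{equation}
Since $Q$ commutes with translations, it obeys Leibniz's rule in $x$ and $v$.

For $R<\infty$ we may replace $k+1$ by $k$ in \eqref{E:bilinear}, with a constant depending on $R$. As $W^{1,1}(\T)\subset L^\infty$, the truncated $Q$ is then a bounded bilinear map in each norm $Y_{n,k}$ with $n\ge1$, and a contraction argument gives a local solution. The same bounds give
\[
Y_{1,k}'\le C(1+Y_{1,0})Y_{1,k},\qquad Y_{n,k}'\le C(1+Y_{n-1,k})Y_{n,k}\quad(n\ge2).
\]
So the solution stays in $\mathcal S$ while $Y_{1,0}$ is finite. It is nonnegative, because its negative part satisfies $\frac d{dt}\|f_-\|_{L^1}\le CY_{1,0}\|f_-\|_{L^1}$.

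For bounds independent of $R$ we use the usual weighted $L^1$ estimate (compare \cite{MMR}). For $k\ge2$ we have $\lr{v'}^k+\lr{v_*'}^k\le\lr v^k+C\lr v^{k-2}\lr{v_*}^k$. Therefore, for $f\geq0$,
\begin{equation}\label{E:linear}
\begin{split}
&\int\lr v^k\sgn(g)\,[Q(f,g)+Q(g,f)]\,dv\\
&\quad\le\int|g|f_*\big(\lr{v'}^k+\lr{v'_*}^k-\lr v^k+\lr{v_*}^k\big)d\lambda\le C|f|_{k+1}|g|_k .
\end{split}
\end{equation}
Differentiate the equation, and apply \eqref{E:linear} with $g=\partial^\alpha f$ and Lemma~\ref{L:density}. The commutator with $v_1\partial_x$ is a derivative of the same order. In the remaining terms both factors have fewer than $|\alpha|$ derivatives. For these we use \eqref{E:bilinear}, with the unweighted factor in $L^\infty_x$. We obtain
\[
Y_{n,k}'\le C(1+Y_{n-1,k+1})Y_{n,k}\qquad(n\ge1,\ k\ge2)
\]
with $C$ independent of $R$. By induction on $n$, all $Y_{n,k}$ are bounded on bounded time intervals, uniformly in $R$. Thus the truncated solutions are global, and by Ascoli's theorem a subsequence converges to a solution of \eqref{E:B} as $R\to\infty$.

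The difference $g$ of two solutions $f,\tilde f$ has the source $\frac12[Q(f+\tilde f,g)+Q(g,f+\tilde f)]$. So \eqref{E:linear} with $k=2$ gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Haff}]
Since $\cH=H+\frac{3m}2\log\Theta+\text{const}$, \eqref{E:H} becomes
\begin{equation}\label{E:cH}
2\big(\cH(t_1)-\cH(t_0)\big)+D(I)+3mW(I)=S(I).
\end{equation}
As $\vartheta'$ is monotone, we have $1-\vartheta'\sim(1+\gamma)as^\gamma$ and $\log(1/J)\sim(2+\gamma)as^\gamma$ at $s=0$. Consequently, for all $s$,
\[
\log(1/J)\le Cs^\gamma,\qquad\log(1/J)\le C(1-e^2)(1+s^2),\qquad 1-e^2\ge c\min(s,1)^\gamma .
\]
Write $\Theta_0=\Theta(t_0)$. The left side of \eqref{E:energy} is at most $3m\Theta_0W(I)$, so
\begin{align}
\int_{s^2\ge K\Theta_0}\log\frac1J\,d\mu_I&\le C(\Theta_0+K^{-1})W(I),\label{E:Stail}\\
\int_{|u|^2\ge K\Theta_0}|u|^2\,d\mu_I&\le C\,\Theta_0W(I)\min(K\Theta_0,1)^{-\gamma/2}.\label{E:utail}
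\end{align}

\noindent{\bf (i) $\Theta\to0$.}
Suppose that $N([0,\infty))<\infty$. Then $H$ and $q([0,t])$ are bounded. The family $f(t)$ is uniformly integrable and tight, so $\iint|u_1|\bar f\bar f_*\ge c>0$. This contradicts \eqref{E:pairs} on long intervals. Hence $N([0,\infty))=\infty$.

Since $\eta>0$ is arbitrary in \eqref{E:SD}, there are intervals $I_k$ with $t_k\to\infty$, $N(I_k)=k$ and $D(I_k)+S(I_k)\le k^{-2}$. If $\Theta$ had a positive limit, then $W(I_k)\to0$, and \eqref{E:utail} would give \eqref{E:UI}. Lemma~\ref{L:relative} would then yield $\Theta(t_k)\to0$, a contradiction.

\noindent{\bf (ii) $\cH\to0$.}
Fix a large $K$ in \eqref{E:Stail}. For large $t_0$ we get $S(I)\le C_1\Theta_0^{\gamma/2}N(I)+mW(I)$, and so
\begin{equation}\label{E:Lyap}
2\big(\cH(t_1)-\cH(t_0)\big)+D(I)+2mW(I)\le C_1\Theta_0^{\gamma/2}N(I).
\end{equation}
Divide a late half line into intervals $I_k=[t_k,t_{k+1}]$ with $N_k=\Theta(t_k)^{-\gamma/8}$. Let $\delta_k$ be the right side of \eqref{E:Lyap} for $I_k$. Then $N_k\delta_k\to0$. Also $\sum\delta_k=\infty$, because $\sum W(I_k)=\infty$ and $\cH\ge0$.

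Call $k$ \emph{slow} if $\cH(t_{k+1})\ge\cH(t_k)-\delta_k$. Infinitely many $k$ are slow. For these, $D(I_k)+W(I_k)+S(I_k)\le C\delta_k$, and \eqref{E:utail} bounds the upper limit in \eqref{E:UI} by $CK^{-\gamma/2}$. By Lemma~\ref{L:relative}, $\cH(t_k)\to0$ along the slow indices. For every other index $\cH(t_{k+1})<\cH(t_k)$, and always $\cH\le\cH(t_k)+\delta_k$ on $I_k$. Therefore $\cH(t)\to0$.

\noindent{\bf (iii) The cooling law.}
Take a new partition, with $N_k=(\cH(t_k)+\Theta(t_k)^{\gamma/2})^{-1/4}$. By \eqref{E:Lyap}, $D(I_k)+W(I_k)\le CN_k^{-3}$, so Lemma~\ref{L:window} applies to the whole sequence. By (ii) and Pinsker's inequality we may take $U_k=0$ and $\theta_k=\Theta(t_k)$. A Gaussian integration gives
\[
\int s^j\,d\mu[\cM_k]=\frac{2m^2}{\sqrt\pi}\,\Gamma(1+j/2)\,(4\theta_k)^{(1+j)/2}.
\]
Thus $\zeta_k=\kappa|I_k|\theta_k^{(1+\gamma)/2}$ is comparable to $N_k\theta_k^{\gamma/2}$, and
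\[
\frac{a|I_k|}{2\theta_k}\int s^{2+\gamma}d\mu[\cM_k]=(2+\gamma)a|I_k|\int s^\gamma d\mu[\cM_k]=3m\zeta_k .
\]
Apply Lemma~\ref{L:window} on $\{s^2\le K\theta_k\}$, and let first $k$ and then $K$ tend to infinity. With \eqref{E:energy} and \eqref{E:Stail} we find
\[
W(I_k)\ge(1-o(1))\zeta_k,\qquad S(I_k)\le(3m+o(1))\zeta_k+o(1)W(I_k).
\]

Put $y=\Theta^{-(1+\gamma)/2}$, $y_k=y(t_k)$ and $\kappa'=\frac{1+\gamma}2\kappa$. The function $y$ increases, and $y_{k+1}/y_k\to1$. The first inequality gives $y_{k+1}-y_k\ge(\kappa'-o(1))|I_k|$, so $\liminf y/t\ge\kappa'$.

For the converse we use the entropy, as is done in \cite{AL13} for homogeneous solutions. Insert the second inequality in \eqref{E:cH} and sum. For fixed small $\ve>0$ and $j>i\to\infty$,
\[
(1-\ve)\log(y_j/y_i)\le(1+\ve)\kappa'(t_j-t_i)/y_i+o(1).
\]
If $j$ is the first index with $y_j\ge(1+\ve)y_i$, this gives $y_j-y_i\le(1+C\ve)\kappa'(t_j-t_i)$ for large $i$. Iterating, and letting $\ve\to0$, we obtain $\limsup y/t\le\kappa'$.
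\end{proof}

We now prove the estimate for the gain term on which the lemmas depend. The measure in the statement has total mass $|u|$, but the bound does not involve $u$.

\begin{lem}\label{L:plane}
There is an absolute constant $C_0\ge1$ such that, for all $u\ne0$ and $\xi\in S^2$, the image of $\pi^{-1}s_+\,d\omega$ under $\omega\mapsto p(s)\,\omega\cdot\xi$ has a density bounded by $C_0$.
\end{lem}

\begin{proof}
We use only that $p$ is $C^1$, increasing and concave, with $s/2\le p\le s$. These properties and the claim are unchanged when $(u,p)$ is replaced by $(u/|u|,\,p(|u|\,\cdot)/|u|)$. So let $|u|=1$. Since $\xi$ may be replaced by $-\xi$, it suffices to bound the density at $y>0$.

Project $\omega$ on a plane containing $u$ and $\xi$. In suitable polar coordinates $(\varrho,\psi)\in(0,1)\times(0,\pi)$, and for some $\alpha\in[0,\pi]$,
\[
s=\varrho\sin\psi,\qquad\omega\cdot\xi=\varrho\sin(\alpha-\psi),\qquad
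\frac{s\,d\omega}\pi=\frac2\pi\frac{\varrho^2\sin\psi}{\sqrt{1-\varrho^2}}\,d\varrho\,d\psi .
\]
For $0<\psi<\alpha$, the function $Y=p(s)\,\omega\cdot\xi$ increases in $\varrho$ from $0$ to
\[
\Lambda(\psi)=p(\sin\psi)\sin(\alpha-\psi).
\]
Moreover $\partial_\varrho Y\ge Y/\varrho$, and $Y\ge\varrho^2\Lambda$ by concavity. With $\ell=\log(\Lambda/y)$, the density at $y$ is therefore at most
\begin{equation}\label{E:dens}
\frac2\pi\int_{\Lambda>y}\frac{(y/\Lambda)^{3/2}\sin\psi}{y\sqrt{1-y/\Lambda}}\,d\psi
\le\frac4\pi\int_{\ell>0}\frac1{\sqrt{\exp\ell-1}}\,\frac{d\psi}{\sin(\alpha-\psi)} .
\end{equation}

Define $\sigma$ by $\sinh\sigma=\cot(\alpha-\psi)$, so that $d\sigma=d\psi/\sin(\alpha-\psi)=\cosh\sigma\,d\psi$. We have
\[
\frac{d\ell}{d\psi}=\frac d{d\psi}\log p(\sin\psi)-\sinh\sigma,
\]
and the first term is nonincreasing. Hence $\ell$ has a single maximum, at $\sigma_0$ say, and
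\[
\Big|\frac{d\ell}{d\sigma}\Big|\ge\frac{|\sinh\sigma-\sinh\sigma_0|}{\cosh\sigma}\ge1-\exp(-|\sigma-\sigma_0|).
\]
Consider the part of the interval $\{\ell>0\}$ on one side of $\sigma_0$. Let $d$ be its length and $b=\frac12(1-\exp(-d))$. Since $1-\exp(-x)$ is concave, $\ell\ge b\zeta$ at distance $\zeta$ from the outer endpoint. This part contributes to the last integral in \eqref{E:dens} at most
\[
\int_0^d\frac{d\zeta}{\sqrt{\exp(b\zeta)-1}}\le\min\big(2\sqrt{d/b},\ \pi/b\big),
\]
which is bounded uniformly in $d$.
\end{proof}

Since $|v'-v|\le|u|$ and $|v'-v_*|\le|u|$, the lemma gives
\begin{equation}\label{E:plane}
\int_{\R^2}Q^+(f,f)(z,v_2,v_3)\,dv_2\,dv_3\le C_0\iint_{|v_1-z|,\,|v_{*1}-z|\le|u|}ff_*\,dv\,dv_* .
\end{equation}
For smooth rapidly decaying $f$ both sides are continuous, so this holds for every $z$.

\section{Proof of Lemma~\ref{L:count} and Lemma~\ref{L:density}}\label{S:global}

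\begin{proof}[Proof of Lemma~\ref{L:count}]
Write $N,D,q$ for the values on $[0,T]$, and let
\[
X=\int_0^T\iint|u_1|\,\overline{ff_*}\,dv\,dv_*\,dt .
\]
We have $\iint|u_1|\bar f\bar f_*\le2m\sqrt{mE(0)}$. So \eqref{E:pairs}, \eqref{E:H} and \eqref{E:SD} give
\[
X\le C+mq\le C+m\sqrt{2N(\eta N+C_\eta)} .
\]

Let $\ve_0=1/(2C_0)$ and $u'=v'-v'_*=u-2p\,\omega$. By Lemma~\ref{L:plane}, for every $u$ at least half of the measure $\pi^{-1}s_+d\omega$ lies where $|u_1'|\ge\ve_0|u|\ge\ve_0|u'|$. Apply \eqref{E:Gibbs} with $\psi=4\eta$ on $\{|u'_1|\ge\ve_0|u'|\}$ and $\psi=0$ elsewhere, and then \eqref{E:Jac}. This gives
\[
2\eta N\le D+(\exp(4\eta)-1)X/\ve_0 .
\]
Since $D\le\eta N+C_\eta$, it follows that
\[
N\le C+4\ve_0^{-1}\exp(4\eta)\,m\sqrt{2N(\eta N+C_\eta)} .
\]
This bounds $N$ if $4m\sqrt{2\eta}\exp(4\eta)<\ve_0$. As $\eta\downarrow2\log(1/e_0)$, the left side tends to $8m\,e_0^{-8}\sqrt{\log(1/e_0)}$, which is at most $8c_0$ by \eqref{E:mass}. Thus $c_0=\ve_0/9$ suffices. Now \eqref{E:H} and \eqref{E:SD} bound $H$ from above, and the energy controls the negative part of $f\log f$.
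\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:density}]
We regard $f$ as a periodic function of $x\in\R$.

\noindent{\bf Part I. The density.}
Let $F(t,x,z)$ and $G(t,x,z)$ be the integrals of $f$ and $Q^+(f,f)$ over the plane $v_1=z$. Put
\[
F^+(t,x,z)=F(0,x-tz,z)+\int_0^tG(t-\tau,x-\tau z,z)\,d\tau .
\]
Dropping the loss term, we have
\begin{equation}\label{E:major}
F(t-\tau,x-\tau z,z)\le F^+(t,x,z),\qquad0\le\tau\le t .
\end{equation}
Let $\varphi(h)=\min(h,1)^{1/4}$. Let $A$ be the least constant such that
\[
\int_ZF^+(t,x,z)\,dz\le A\,\varphi(|Z|)
\]
for all $t\le T$, all $x$ and all bounded intervals $Z$. It is finite, and $\rho\le A$. We shall bound it.

Fix $t,x,Z$ and put $h=|Z|$. For $r\in2^{\mathbb Z}$, let $G_r(t,x,z)$ be the integral of $ff_*$ over
\[
r/2<|u|\le r,\qquad|v_1-z|\le r,\qquad|v_{*1}-z|\le r,
\]
and let $g_r(\tau)=\int_ZG_r(t-\tau,x-\tau z,z)\,dz$ for $0<\tau\le t$. By \eqref{E:plane},
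\begin{equation}\label{E:sum}
\int_ZF^+dz\le C\varphi(h)+C_0\sum_r\int_0^tg_r(\tau)\,d\tau .
\end{equation}
Let $N_0\ge1$ be the bound of Lemma~\ref{L:count} and $K=8C_0N_0$. We may assume $A\ge2K$. We split each integral at the time $\tau_r$ given by
\[
r\tau_r=\frac K{A\varphi(h)} .
\]

\noindent{\bf (i) $\tau\ge\tau_r$.}
Let $n_r(t)$ be the part of $\int\sN\,dx$ coming from $r/2<|u|\le r$. Change variables to $y=x-\tau z$. For fixed $v$, the variable $y$ runs over an interval of length at most $\tau\min(h,2r)$. It covers $\T$ at most once if $hT\le1$, and at most $1+2r\tau$ times in general. Hence
\[
g_r(\tau)\le\Big(\frac2{r\tau}+4\cdot\mathbf1_{hT>1}\Big)n_r(t-\tau),
\]
and therefore
\begin{equation}\label{E:long}
C_0\sum_r\int_{\tau_r\le\tau\le t}g_r\,d\tau\le\Big(\frac A4+C\Big)\varphi(h).
\end{equation}

\noindent{\bf (ii) $\tau\le\tau_r$.}
In $G_r$, one of the two velocities has modulus at least $r/4$. Integrating out the other one, we get $g_r\le4A\varphi(r)k_r$, where
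\[
k_r(\tau)=\int_Z\int_{|v|\ge r/4,\ |v_1-z|\le r}f(t-\tau,x-\tau z,v)\,dv\,dz .
\]
The inner integral is at most $2A\varphi(r)$. Also, by \eqref{E:major},
\[
F(t-\tau,x-\tau z,z+\zeta)\le F^+(t,x+\tau\zeta,z+\zeta),
\]
which we may integrate first over $z\in Z$ and then over $|\zeta|\le r$. Thus
\begin{equation}\label{E:k1}
k_r(\tau)\le2A\min\big(h\varphi(r),\,r\varphi(h)\big).
\end{equation}

On the other hand, $\tau k_r(\tau)$ is the integral of $f(t-\tau)$ over the set
\[
B=\{(y,v):\ y\in x-\tau Z,\ |y+\tau v_1-x|\le r\tau,\ |v|\ge r/4\}.
\]
Its sections at fixed $v$ have length at most $T$ if $h\le1$, and at most $2K/A\le1$ if $h>1$. So $B$ covers $\T\times\R^3$ a bounded number of times. For $V\ge1$, its part in $\{|v|\le V\}$ has measure at most $CV^2r\tau\min(h,V)\le CV^3K/A$. By Lemma~\ref{L:count} and the energy bound, for all $\Lambda>1$,
\[
\tau k_r(\tau)\le C\min\Big(\frac{\Lambda V^3K}A+\frac1{\log\Lambda}+\frac1{V^2},\ \frac1{r^2}\Big).
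\]
Hence $\tau k_r(\tau)\le\ve(A)^2\min(1,r^{-1})$, where $\ve(A)\to0$ as $A\to\infty$, independently of $t,x,Z,r$ and $R$. The geometric mean of this bound and \eqref{E:k1} is integrable at $\tau=0$, and gives
\[
\int_{\tau\le\min(\tau_r,t)}g_r\,d\tau\le CA\,\ve(A)\,\varphi(r)\min\Big(1,\frac{h\varphi(r)}{r\varphi(h)}\Big)^{1/2}\min(1,r^{-1/2}).
\]
The factors depending on $r$ have sum at most $C\varphi(h)$. This is clear for $h\ge1$. For $h<1$ they are at most $r^{1/4}$ when $r\le h$, $h^{1/4}(h/r)^{1/8}$ when $h<r\le1$, and $h^{3/8}/r$ when $r>1$.

With \eqref{E:sum} and \eqref{E:long} we arrive at $A\le C+A/4+C\ve(A)A$. Therefore $A\le C$, and $\rho\le C$.

\noindent{\bf Part II. The moments.}
Let $\rho_V=\int_{|v|\ge V}f\,dv$ and $m_V=\sup_{t\le T}\bar\rho_V$. In a collision with $|v_*|\le|v|$, both outgoing speeds are at most $2|v|$. Apply Duhamel's formula and Lemma~\ref{L:plane}, and decompose the larger incoming speed dyadically. For dyadic $V\ge2$ and any $k$ we get
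\[
\rho_V(t,x)\le C_kV^{-k}+C\sum_{V'\ge V/2}\int_0^t\int_{|z|\le4V'}(\rho\,\rho_{V'})(t-\tau,x-\tau z)\,dz\,d\tau .
\]
By Part I, the inner integral is at most $C\min\big(V',(\tau^{-1}+V')m_{V'}\big)$. Hence
\begin{equation}\label{E:tail}
\rho_V\le C_kV^{-k}+C\sum_{V'\ge V/2}\big(V'm_{V'}+(V')^{1/4}m_{V'}^{3/4}\big).
\end{equation}
Since $m_V\le E(0)V^{-2}$, this gives $\rho_V\le C/V$, and so $\int_{|v_*|\le|v|}|v_*|^2f_*\,dv_*\le C|v|$. For $k\ge2$ we use $|v'|^k+|v_*'|^k\le(|v|^2+|v_*|^2)^{k/2}$ to obtain
\[
\frac d{dt}\iint|v|^kf\le C\int_\T\iint_{|v_*|\le|v|}|v|^{k-1}|v_*|^2ff_*\le C\iint|v|^kf .
\]
Thus $m_V$ decays faster than any power of $V$. By \eqref{E:tail}, so does $\sup\rho_V$.
\end{proof}

\section{Proof of Lemma~\ref{L:window} and Lemma~\ref{L:relative}}\label{S:long}

We begin with a statement about functions of $v$ alone. It assumes no bound on energy or entropy. Compactness comes from iterating the gain term, as in \cite{Ab}. Let $\Pi_{U,\theta}$ be the probability density on $\R^6$ proportional to $|u|M_{U,\theta}(v)M_{U,\theta}(v_*)$.

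\begin{lem}\label{L:local}
Let $e_0=1$. For a Schwartz function $g\ge0$ on $\R^3$, $g\not\equiv0$, let $U$ be its mean velocity, $r=\sN/|g|_0^2$ and $\theta=\pi r^2/16$. For every $\ve>0$ there is $\delta>0$ such that $r\le\delta$ and $\sD\le\delta\sN$ imply
\[
\big\|\sN^{-1}|u|gg_*-\Pi_{U,\theta}\big\|_{L^1(\R^6)}\le\ve .
\]
\end{lem}

\begin{proof}
Take a sequence with $r_k\to0$ and $\sD/\sN\to0$. After multiplication by a constant, a dilation and a translation, we have $|g_k|_0=\sN=1$ and $\int|v|g_k\le1$. The coefficient becomes $e(r_ks)$, so $p_k(s)\to s$ in $C^1_{\rm loc}(0,\infty)$. The mean relative speed of $M_{U,\theta}$ is $4\sqrt{\theta/\pi}$. So it suffices to show that a subsequence of $g_k$ converges to a Maxwellian in $L^1(\lr v\,dv)$.

The functions $\nu_k=Lg_k$ are $1$-Lipschitz, with $\nu_k\ge\frac12$ and $|\nu_k-|v||\le1$. Let $\mu_k=\mu[g_k]$ and let $\mu_k'$ be its image under the collision map. By Lemma~\ref{L:entropy}, $\|\mu_k'-\mu_k\|\to0$.

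We have $\mu_k(|v|>K,|v_*|>K)\le2/K$. By Lemma~\ref{L:plane}, if $|u|\ge8C_0K$ then at least half of the collisions produce $|v'|,|v'_*|>K$. Hence $\mu_k(|u|\ge8C_0K)\le4/K+o(1)$, and the sequence $\lr vg_k$ is tight. Along a subsequence it converges narrowly, and $\nu_k$ converges locally uniformly.

Now $\nu_kg_k=Q^+(g_k,g_k)+o(1)$ in $L^1$, and $|Q^+(g_k,\tilde g)|_0\le|\nu_k\tilde g|_0$ for any $\tilde g$. Therefore
\begin{equation}\label{E:iterate}
\begin{split}
\nu_kg_k&=Q^+\big(g_k,\nu_k^{-1}Q^+(g_k,g_k)\big)+o(1)\\
&=\iiint\mathcal Q_k(v,w,w_*)\,g_k(v)g_k(w)g_k(w_*)\,dv\,dw\,dw_*+o(1).
\end{split}
\end{equation}
Here, with $w'=w-p_k((w-w_*)\cdot\omega_1)\,\omega_1$, the measure $\mathcal Q_k(v,w,w_*)$ is the image of
\[
\frac{((w-w_*)\cdot\omega_1)_+\,((v-w')\cdot\omega_2)_+}{\pi^2\,\nu_k(w')}\,d\omega_1\,d\omega_2
\]
under $(\omega_1,\omega_2)\mapsto v-p_k((v-w')\cdot\omega_2)\,\omega_2$. Its mass is at most $C\lr v|w-w_*|$.

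For $w\ne w_*$ the limiting map has rank $3$ almost everywhere. Indeed $\omega_2$ fixes the direction seen from $v$, while $w'$ runs over a sphere and changes the distance. By Lemma~\ref{L:image}, $\mathcal Q_k$ converges in total variation along every convergent sequence of arguments; this is trivial when $w=w_*$ in the limit. So $\mathcal Q_k$ converges locally uniformly to a continuous $L^1$-valued function. By tightness, the right side of \eqref{E:iterate} converges in $L^1$.

Thus $g_k\to g$ in $L^1(\lr v\,dv)$, and $\mu[g]$ is invariant under elastic collisions, that is, $g'g'_*=gg_*$. Convolution with a Gaussian preserves this identity and makes $g$ smooth and positive. The classical description of collision invariants \cite{CIP} then shows that $g$ is a Maxwellian.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:window}]
It suffices to prove the claim along a subsequence of any subsequence. By \eqref{E:H}, $q(I_k)\to0$. So $\bar f(t)=g_k+o(1)$ in $L^1$, uniformly on $I_k$, where $g_k=\bar f(t_k)$.

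\noindent{\bf Part I. Local equilibrium.}
Give $I_k\times\T$ the probability $N_k^{-1}\sN\,dx\,dt$. Define $r,U,\theta$ at each point as in Lemma~\ref{L:local}. Clearly $\sD/\sN\to0$ in probability. At each point at least half of the collisions have $|u|\ge r/2$, and the energy lost during $I_k$ tends to zero. By \eqref{E:energy}, $r\to0$ in probability. Lemma~\ref{L:local} now gives
\begin{equation}\label{E:loceq}
\int_{I_k}\int_\T\big\||u|ff_*-\sN\,\Pi_{U,\theta}\big\|_{L^1(\R^6)}\,dx\,dt=o(N_k).
\end{equation}
Let $P_k$ be the law of $(U,\theta)$. By \eqref{E:pairs}, in $L^1(\R^6)$,
\begin{equation}\label{E:mixture}
\cX_k:=\frac1{N_k}\int_{I_k}|u_1|\bar f\bar f_*\,dt=\int\frac{|u_1|}{|u|}\,\Pi_{U,\theta}\,dP_k+o(1).
\end{equation}
Each density $|u_1||u|^{-1}\Pi_{U,\theta}$ has mass $\frac12$. Average the inequality $|u_1|\le|v_1-w_1|+|w_1-v_{*1}|$ against $\bar f(w)\,dw/m$. This gives, uniformly in $B\subset\R^3$,
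\begin{equation}\label{E:triangle}
\cX_k(B\times B)\le g_k(B)/m+o(1).
\end{equation}

\noindent{\bf Part II. The local Maxwellians agree.}
The substitution $b^3f(t_k+t/b,\,x+w_1t/b,\,w+bv)$, with $b>0$ and $w\in\R^3$, preserves \eqref{E:B} with $e(s)$ replaced by $e(bs)$. It also preserves $m,N,D,S,q,W$ and $\cH$. We use it to arrange that $I_k=[0,T_k]$ and that $1$ is a median of $\theta$ under $P_k$.

Let $B$ be the complement of a slab $\{|v_1-z|\le c\}$, with $c$ a small absolute constant. The part $\theta\ge1$ of \eqref{E:mixture} gives $\cX_k(B\times B)\ge\frac15-o(1)$. By \eqref{E:triangle}, $g_k(B)\ge m/6$ for all $z$ and large $k$. Hence $\iint|u_1|\bar f\bar f_*\ge c$, and $T_k\le CN_k$.

The part $\theta\le1$ gives $\cX_k(|u|\le1)\ge c$. The set $\{|u|\le1\}$ is covered by the products $B_i\times B_i$, where $B_i$ are the balls of radius $2$ centered on $\mathbb Z^3$. The balls with $g_k(B_i)\le\ve$ contribute at most $C\ve+o(1)$, and there are at most $C/\ve$ others. So $\cX_k(B_i\times B_i)\ge c$ for some $i$, and we move this ball to the origin. In particular $T_k\ge cN_k$.

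Pass to a subsequence with $T_k/N_k\to\tau\in(0,\infty)$, $g_k\to g$ vaguely on $\R^3$, and $P_k\to P$ vaguely on $\R^3\times(0,\infty)$. Test \eqref{E:mixture} with continuous functions compactly supported in $\{u_1\ne0\}$. On this set we obtain
\[
\tau\,g\otimes g=\int\frac{\sqrt\pi}{4\sqrt\theta}\,M_{U,\theta}\otimes M_{U,\theta}\,dP,
\]
and both sides are nonzero there. The right side is absolutely continuous. If $g$ charged a plane $\{v_1=z\}$, it would therefore vanish off that plane, and the left side would be zero. So $g$ charges no such plane, and the identity holds on all of $\R^6$.

Normalize both sides to have mass one, and test with $\psi\otimes1$ and $\psi\otimes\psi$. We see that $\int\psi M_{U,\theta}$ has variance zero for every bounded $\psi$. Thus $P$ is carried by one point, and $g$ is a multiple of the corresponding Maxwellian. After a fixed change of variables, $g=m'M$ with $M=M_{0,1}$ and $0<m'\le m$.

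We check that nothing escapes to infinity. For every $K$,
\begin{equation}\label{E:cross}
\sup_{U,\theta}\Pi_{U,\theta}(|v|\le K,\,|v_*|\ge K')\to0\qquad(K'\to\infty).
\end{equation}
On the other hand, $\cX_k(|v|\le1,|v_*|\ge K')\ge c\,g_k(|v|\ge K')-o(1)$. So $g_k$ is tight and $m'=m$. Then \eqref{E:cross}, and \eqref{E:triangle} with $B=\{|v|>K\}$, show that $\cX_k$ is tight. Comparing total masses, we find that $P$ is a probability and that $4\tau m^2=\sqrt\pi$. With $n=\sqrt\pi\,\sN/4$, \eqref{E:loceq} becomes
\begin{equation}\label{E:same}
\begin{split}
&\int_0^{T_k}\!\!\int_\T\big\||u|(ff_*-nMM_*)\big\|_{L^1(\R^6)}\,dx\,dt=o(T_k),\\
&\int_0^{T_k}\!\!\int_\T n\,dx\,dt=(m^2+o(1))T_k .
\end{split}
\end{equation}
Let $\cM_k$ be $mM$ written in the original variables. Then \eqref{E:same} gives the assertion about $\mu_{I_k}$. Also $\theta_k\to0$, since $r\to0$ in probability in those variables.

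\noindent{\bf Part III. Spatial homogeneity.}Let $L_1f(z)=\int|z-v_{*1}|f_*\,dv_*$, and let $I^1,I^2,I^3$ be the consecutive thirds of $[0,T_k]$. We have $T_k\to\infty$ and $g_k\to mM$ narrowly, and $L_1M(z)$ is comparable to $\lr z$. So \eqref{E:line} gives, uniformly in $x$ and $z$,
\[
\int_{I^i}L_1f(t,x+tz,z)\,dt\ge(1-o(1))\frac{mT_k}3L_1M(z).
\]
Put
\[
f^\flat(x,v)=\min_{0\le t\le T_k}f(t,x+tv_1,v),\qquad
\phi_i(x,v)=\frac3{mT_k}\int_{I^i}n(t,x+tv_1)\,dt .
\]
For each $t$, the $L^1$ distance between $f(t,x+tv_1,v)$ and $f^\flat$ is at most $q(I_k)$. By \eqref{E:same}, $fL_1f=nML_1M$ up to an error $o(T_k)$ in $L^1(dt\,dx\,dv)$. Integrating this along characteristics, we get
\[
\|(f^\flat-M\phi_i)_+\|_{L^1}\to0,\qquad i=1,2,3 .
\]
Hence each of the three numbers $\iint M\phi_i$ is at least $m-o(1)$. Their sum is $3m+o(1)$, so each tends to $m$.

Under $M\,dx\,dv$, the law of $(x+tv_1,x+t'v_1)$ on $\T^2$ has a density which tends uniformly to $1$ as $|t-t'|\to\infty$. Therefore $\iint M\phi_1\phi_3\to m^2$. For $\phi=\min(\phi_1,\phi_3)$ we now have
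\[
\iint M\phi\ge m-o(1),\qquad\iint M\phi^2\le m^2+o(1).
\]
It follows that $\iint M(\phi-m)^2\to0$. Since $f^\flat$ has mass $m-o(1)$, it tends to $mM$ in $L^1$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:relative}]
We use the variables in which $I_k=[0,T_k]$ and $\cM_k=\cM=mM$. Then $T_k$ is comparable to $N_k$. Set
\[
\Phi=f\log(f/\cM)-f+\cM\ge0,\qquad\cK=\iint\Phi(0)\,dx\,dv .
\]
Among uniform Maxwellians, the one with the same moments as $f$ minimizes the relative entropy, so $\cH(t_k)\le\cK$. Young's inequality $\frac14|v|^2f\le\Phi+\cM\exp(|v|^2/4)$ shows that
\[
\tilde\Theta:=\Theta(t_k)/\theta_k\le C(1+\cK).
\]
It suffices therefore to prove that $\cK\to0$.

We apply Lemma~\ref{L:inter} to two balance laws. The first is $(a_2,b_2)=\int(1,v_1)\Phi\,dv$, with source $\frac12(\sS-\sD)+\frac12\int|v|^2Q(f,f)\,dv$. This source has $L^1$ norm at most $o(1)+C\tilde\Theta W(I_k)=o(1+\cK)$. In particular $\bar a_2=\cK+o(1+\cK)$ on $[0,T_k]$. The second is
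\[
(a_1,b_1)=\int(1,v_1)\big(\sgn v_1-\beta(t)\big)f^\circ\,dv,\qquad f^\circ=\min(f,\cM)\mathbf1_{|v|\le1},
\]
where $\beta(t)$ is chosen so that $\bar a_1=0$. We have $|(\partial_t+v_1\partial_x)f^\circ|\le|Q(f,f)|$. With Lemma~\ref{L:window} this gives $\beta=o(1)$, $\int|\beta'|\,dt=o(1)$ and $\bar b_1\ge c>0$, and the source is $o(1)$ in $L^1$. Lemma~\ref{L:inter} yields
\begin{equation}\label{E:hypo}
c\,\cK\le\frac1{T_k}\int_0^{T_k}\!\!\int_\T\iint|u|\,\Phi f^\circ_*\,dv\,dv_*\,dx\,dt+o(1+\cK).
\end{equation}
We fix $K\ge2$ and estimate the average on three regions. Below, $\ve(K)$ denotes quantities which are independent of $k$ and tend to $0$ as $K\to\infty$.

\noindent{\bf (i) $|v|\le K$ and $\log f\le K^2$.}
Here $\Phi\le C_K|f-\cM|$, and the contribution is $o(1)$.

\noindent{\bf (ii) $|v|>K$ and $\log f\le|v|^2$.}
Here $\Phi\le C|v|^2f+\cM$ and $|v|\le2|u|$. The contribution is at most
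\[
\ve(K)+\frac C{N_k}\int_{|u|\ge K/2}|u|^2\,d\mu_{I_k}.
\]
Use \eqref{E:UI} where $|u|^2\ge K\tilde\Theta$, and Lemma~\ref{L:window} elsewhere. The result is at most $(\ve(K)+o(1))(1+\cK)$.

\noindent{\bf (iii) $\log f>\max(K^2,|v|^2)$.}
Here $\Phi\le Cf\log f$. We may replace $|u|\,dv\,dv_*$ by $2\,d\lambda$, restricted to angles between $u$ and $\omega$ in $[\pi/6,\pi/3]$.

On the part where $f'f'_*\le f^{1/2}$ and $|v_*|\le1$, we use $f^\circ_*\le f_*$ and \eqref{E:Gibbs} with $\psi=\frac14\log f$. As $\lr vf^{3/4}\le\ve(K)f$ in this region, that part contributes at most $CD(I_k)/T_k+\ve(K)$.

On the remaining part, $v'$ or $v'_*$ lies in $B=\{w:f(w)>f(v)^{1/4}\}$. Fix $v$. At a fixed admissible angle, the distances
\[
|v'-v|=p(s),\qquad|v_*'-v|=\big(|u|^2-s^2+(s-p(s))^2\big)^{1/2}
\]
vanish at $u=0$ and have derivative at least $\frac14$ with respect to $|u|$. By rotation invariance, the images of $dv_*\,d\omega$ under $v'$ and $v'_*$ therefore have bounded densities. Moreover $Lf(v)\ge cf^{1/4}|B|^{4/3}$, so $|B|\le C(1+Lf)f^{-3/16}$. Since $f^\circ_*\le C$ and $s\le C\lr v$, integration in $(v_*,\omega)$ leaves at most
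\[
C\lr v(1+Lf)f^{13/16}\log f\le\ve(K)(1+Lf)f .
\]
The contribution of this part is at most $\ve(K)(m+N_k/T_k)$.

Altogether \eqref{E:hypo} gives $\cK\le(\ve(K)+o(1))(1+\cK)$ for every $K$. Hence $\cK\to0$.
\end{proof}

\section{Some tools}

The first lemma is a form of the inelastic entropy identity of Gamba, Panferov and Villani \cite{GPV}. It holds with or without the truncation $|u|\le R$. Let $\mathcal T(v,v_*,\omega)=(v',v'_*,-\omega)$ be the collision map, and let $\mu'$ be the image of $\mu=\mu[f]$ under $\mathcal T$.

\begin{lem}[Entropy identity]\label{L:entropy}
For measurable $\psi(v,v_*,\omega)\ge0$,
\begin{align}
\int J\,(\psi\circ\mathcal T)\,d\lambda&\le\int\psi\,d\lambda,\label{E:Jac}\\
\int\psi\,d\mu&\le\sD+\int(\exp\psi-1)\,Jf'f'_*\,d\lambda .\label{E:Gibbs}
\end{align}
Moreover $\sD\ge0$ and $|Q(f,f)|_0\le\|\mu'-\mu\|\le\sqrt{2\sN\sD}$. For a solution, $\sD$ is locally integrable and
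\[
\partial_t\int f\log f\,dv+\partial_x\int v_1f\log f\,dv=\tfrac12(\sS-\sD).
\]
\end{lem}

\begin{proof}
For fixed $\omega$, the map $\mathcal T$ preserves $v+v_*$ and the tangential part of $u$, and replaces $s$ by $\vartheta(s)$. It is injective and does not increase $|u|$. Since $\vartheta\,d\vartheta=Js\,ds$, its Jacobian for $\lambda$ is $J$. This proves \eqref{E:Jac}, and shows that $\sD$ is the relative entropy of $\mu'$ with respect to $\mu$. Both measures have mass $\sN$, and their first marginals are $Q^+$ and $Q^-$. The bounds on $\sD$ follow from Pinsker's inequality.

With $A=ff_*$ and $A'=Jf'f'_*$ we have $A\psi\le A\log(A/A')-A+A'\exp\psi$, and $\int A'd\lambda\le\int A\,d\lambda$. This gives \eqref{E:Gibbs}.

Finally, multiply the equation by $1+\log f_\ve$, where $f_\ve=f+\ve\exp(-|v|^2)$, and integrate in $v$. The collision term is
\[
\frac12\int\log(f_\ve'f'_{\ve*})\,d\mu-\frac12\int\log(f_\ve f_{\ve*})\,d\mu .
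\]
Both integrals converge monotonically as $\ve\downarrow0$, and the second has a locally bounded limit. Integration in $t$ and $x$ shows that the first has a locally integrable limit, and the identity follows.
\end{proof}

The next lemma is the interaction estimate of Bony \cite{Bo} and Cercignani \cite{Ce}. Its consequences \eqref{E:pairs} and \eqref{E:line} are variants of \cite[Lemma 2.2]{Zh}.

\begin{lem}[Interaction estimate]\label{L:inter}
Let $\partial_ta_i+\partial_xb_i=\sigma_i$ on $I\times\T$ for $i=1,2$, where $I=[t_0,t_1]$, the $a_i,b_i$ are continuous and the $\sigma_i$ are integrable. With $\|\cdot\|_1$ the norm of $L^1(\T)$,
\[
\begin{split}
&\Big|\int_I\Big(\overline{b_1a_2-a_1b_2}-(\bar b_1\bar a_2-\bar a_1\bar b_2)\Big)dt\Big|\\
&\qquad\le\frac12\sum_{t=t_0,t_1}\|a_1\|_1\|a_2\|_1+\frac12\int_I\big(\|\sigma_1\|_1\|a_2\|_1+\|a_1\|_1\|\sigma_2\|_1\big)dt .
\end{split}
\]
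In particular every solution satisfies, for all $x$ and $z$,
\begin{align}
\iint|u_1|\,\Big|\int_I\big(\overline{ff_*}-\bar f\bar f_*\big)dt\Big|\,dv\,dv_*&\le m^2+m\,q(I),\label{E:pairs}\\
\int|v_1-z|\,\Big|\int_I\big(f(t,x+tz,v)-\bar f(t,v)\big)dt\Big|\,dv&\le m+q(I).\label{E:line}
\end{align}
\end{lem}

\begin{proof}
Let $\chi$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $|\chi|\le\frac12$ and $\chi'=\delta_0-1$. Differentiating $\iint\chi(x-y)a_1(x)a_2(y)\,dx\,dy$ in time gives the first inequality. For \eqref{E:pairs}, take $a_1=f(\cdot,\cdot,v)$ and $a_2=f(\cdot,\cdot,v_*)$, and integrate in $v,v_*$. For \eqref{E:line}, let $a_2$ tend to a unit mass moving with velocity $z$.
\end{proof}

The last lemma is an elementary case of known results on image measures; see \cite{ABP}.

\begin{lem}[Convergence of image measures]\label{L:image}
Let $\Omega$ be a Riemannian manifold, and let $\Psi_k\to\Psi$ in $C^1_{\rm loc}(\Omega;\R^d)$, where $d\Psi$ has rank $d$ almost everywhere. If $g_k\to g$ in $L^1(\Omega)$, then the image of $g_k$ under $\Psi_k$ converges in total variation to the image of $g$ under $\Psi$, which is absolutely continuous.
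\end{lem}

\begin{proof}
By approximation and a partition of unity, we may assume that $g_k=g$ is continuous and supported near a point of rank $d$. There, adding the same coordinate functions to $\Psi_k$ and $\Psi$ produces diffeomorphisms which converge in $C^1$. The change of variables formula gives the convergence of their image densities in $L^1$. Now project on $\R^d$.
\end{proof}

\end{document}
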